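\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\con}{con}

\begin{document}
\title{Optimal spread and the threshold problem for Vizing's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple graph with $n$ vertices and maximum degree $\Delta$. By Vizing's theorem, $G$ has a proper edge-coloring with $\Delta+1$ colors. The threshold question asks whether such a coloring survives when each edge may use only a short random list of these colors.

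We show that lists of size $O(\log n)$ suffice for every $G$. This is best possible up to the constant factor. The result follows from the construction of an $O(1/\Delta)$-spread distribution on proper $(\Delta+1)$-edge-colorings, for every graph with $\Delta\ge C\log n$. For bipartite graphs we construct such a distribution with no restriction on $\Delta$.
\end{abstract}
\maketitle

\section{Introduction}

A proper edge-coloring of a graph $G$ with $q$ colors can be viewed as a subset of $E(G)\times[q]$. The following notion measures how evenly a random coloring is distributed in this set.

\begin{definition}
A random set $X$ is \emph{$p$-spread} if $\Pr[S\subseteq X]\le p^{|S|}$ for every set $S$.
\end{definition}

A random $q$-coloring is at best $1/q$-spread. By a theorem of Frankston, Kahn, Narayanan and Park \cite{FKNP}, coming within a constant factor of this bound implies colorability from random lists of logarithmic size.

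For vertex colorings with $\Delta+1$ colors, these questions are well understood. The palette sparsification theorem of Assadi, Chen and Khanna \cite{ACK} says that random lists of size $O(\log n)$ suffice. Kahn and Kenney \cite{KK} found the best constant, and Ashvinkumar and Kenney \cite{AK} constructed an $O(1/\Delta)$-spread coloring. Applied to line graphs, these results require $2\Delta-1$ colors.

For edge-colorings with fewer colors, attention has centered on complete graphs. Casselgren and H\"aggkvist \cite{CH} conjectured that random lists of size $O(\log n)$ out of $n$ colors suffice for $K_{n,n}$, and Luria and Simkin \cite{LS} proved the corresponding statement for $(1+\eps)n$ colors. After progress in \cite{SSS,KKKMO}, the conjecture was proved by Keevash \cite{Ke} and by Jain and Pham \cite{JP}. Their results also cover complete graphs and dense quasirandom regular bipartite graphs.

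Here we treat arbitrary simple graphs, with exactly the $\Delta+1$ colors of Vizing's theorem. We begin with the bipartite case.

\begin{thm}\label{thm:bip}
There is an absolute constant $C$ such that every bipartite graph of maximum degree $\Delta$ has a $C/\Delta$-spread random proper $(\Delta+1)$-edge-coloring.
\end{thm}

The proof is in Section \ref{sec:bip}. Although $\Delta$ colors suffice to color a bipartite graph, the extra color is needed here. Take two copies of $K_{\Delta,\Delta}$ minus an edge, and join them by two edges to form a regular bipartite graph. By parity, these two edges have the same color in every $\Delta$-edge-coloring.

Our main result, proved in Section \ref{sec:gen}, concerns general graphs.

\begin{thm}\label{thm:gen}
There is an absolute constant $C$ such that every graph with $n\ge2$ vertices and maximum degree $\Delta\ge C\log n$ has a $C/\Delta$-spread random proper $(\Delta+1)$-edge-coloring.
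\end{thm}

In Section \ref{sec:lists} we deduce the edge analogue of the palette sparsification theorem. It holds for all $\Delta$.

\begin{thm}\label{thm:lists}
There is an absolute constant $C$ for which the following holds. Let $G$ have $n$ vertices and maximum degree $\Delta$. Give each edge, independently, a uniformly random list of $\min\{\lceil C\log n\rceil,\Delta+1\}$ colors from $[\Delta+1]$. Then, with probability tending to $1$ as $n\to\infty$, $G$ has a proper edge-coloring from these lists.
\end{thm}

The order $\log n$ is optimal. If $G=K_{1,n-1}$ and the lists have size at most $\frac12\log n$, then with high probability at least two colors appear in no list. The example above shows that $\Delta+1$ cannot be replaced by the chromatic index, even for lists of size $o(\sqrt\Delta)$. We do not determine the best constant in Theorem \ref{thm:lists}, nor whether the bound on $\Delta$ in Theorem \ref{thm:gen} can be dropped.

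Our starting point is the method of Luria and Simkin \cite{LS}. They remove random perfect matchings one at a time, using the randomness of each matching to keep the remaining graph pseudorandom, and they reserve a few colors for what the main procedure leaves uncolored. We follow this plan, with pseudorandomness replaced by spectral approximation of $G$. We combine it with recursive splitting, as in \cite{JP,Ke}, and with a reduction to a bipartite graph in the manner of Perkovi\'c and Reed \cite{PR}.

The new difficulty is that a general graph may have many small cuts, and optimal spread requires us to control all of them in subgraphs of \emph{constant} degree. For this we prove two spread versions of the Kadison--Singer theorem of Marcus, Spielman and Srivastava \cite{MSS}. Their proofs, and the work they build on, are given in the appendices.

\subsection{Notation}
We write $|z|$ and $|z|_1$ for the Euclidean and $\ell_1$ norms. Products of vectors are coordinatewise. Quadratic forms are identified with real symmetric matrices and compared pointwise. For a positive definite form $N$ we put $\tr_N\cA=\tr(N^{-1}\cA)$.

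We use the following immediate facts without comment. Suppose that a random set is built in stages, and that stage $i$ is $p_i$-spread given the earlier stages. Then the union is $\sum p_i$-spread. It is $\max p_i$-spread if the stages have fixed disjoint ground sets. A stage that aborts outputs the empty set. Conditioning on an event of probability at least $1/2$, such as not aborting, at most doubles the spread.

\section{Proof of Theorem \ref{thm:bip}}\label{sec:bip}

Let $G$ be a $\Delta$-regular graph on $V$, not necessarily bipartite, and let $q=\Delta+1$. Attach to each vertex a \emph{half-edge}, which contributes $1$ to its degree, and call the resulting $q$-regular graph $\hat G$. Half-edges count as edges, and the edges of $G$ are called \emph{ordinary}. Subgraphs are spanning, and are identified with their edge sets and indicator vectors. A partition of $\hat G$ into $q$ perfect matchings gives a proper $q$-edge-coloring of $G$.

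We work in the bipartite double cover. Let $\tilde V=\{v^+,v^-:v\in V\}$ and $s(v^\pm)=\pm1$. Let $*$ be an additional point, at which every vector $z\in\mathbb R^{\tilde V}$ is taken to vanish. The \emph{lifts} of an edge $uv$ are $(u^+,v^-)$ and $(v^+,u^-)$. Those of the half-edge at $v$ are $(v^+,*)$ and $(*,v^-)$. For a pair $a=(u,v)$ put $\nabla_az=z_u-z_v$.

Let $P$ be the symmetric matrix on $\tilde V$ with $P_{uv}=1/q$ if $u,v$ are the ends of a lift, and $P_{uv}=0$ otherwise. Write $\bar z=Pz$, and for $1\le K\le q$ set
\[
\cE(z)=\frac1q\sum_{\text{lifts }a}(\nabla_az)^2=z^{\mathsf T}(I-P)z,\qquad \cE_K(z)=\cE(z)+\frac{K-1}q|z|^2 .
\]
The eigenvalues of $P$ lie in $[-\Delta/q,\Delta/q]$. With the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{eq:basic}
|z-\bar z|^2\le2\cE(z),\qquad \cE_K(\bar z)\le\cE_K(z)\le3|z|^2,\qquad \bar z_u^2\le\frac{|z|^2}q\le\frac{\cE_K(z)}K .
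\end{equation}
In particular $z_u^2\le6\cE(z)$. If $z$ is a 0-1 vector, then $q|z_u-\bar z_u|$ counts the lifts $a$ at $u$ with $\nabla_az\ne0$. Hence
\begin{equation}\label{eq:l1}
|z-\bar z^2|_1\le2|z-\bar z|_1\le4\cE(z).
\end{equation}

A \emph{frame} is either $T=\tilde V$, or $T=A^+\cup B^-$ for a partition $V=A\cup B$. A lift is \emph{in $T$} if its ends lie in $T\cup\{*\}$. In the second case, half-edges and edges between $A$ and $B$ are \emph{crossing}, and each has one lift in $T$. The other edges are \emph{inner}, and have none.

Let $w$ be a real weighting of the edges that have a lift in $T$. Summing over the lifts in $T$, put
\[
Q_w(z)=\sum_aw_a(\nabla_az)^2,\qquad \varphi_w(z)=\sum_aw_a\nabla_az=\sum_{u\in T}s(u)\deg_w(u)z_u .
\]
We also write $s(z)=\sum_{u\in T}s(u)z_u$. Let $\|w\|$ be the least $\lambda$ such that $|Q_w(z)|\le\lambda\cE(z)$ for all $z$, and $|\varphi_w(z)|\le\lambda\cE(z)$ for all 0-1 vectors $z$. This is a seminorm. For $w\ge0$ the second condition follows from the first. So the seminorm is monotone on nonnegative weightings, and every subgraph has norm at most $q$.

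For a 0-1 vector $y$ on $T$, let $\cp_K(y)$ be the minimum of $\cE_K(z)$ over its 0-1 extensions $z$ to $\tilde V$. Let $\con(w)$ be the largest $\lambda$ such that $Q_w(y)\ge\lambda\cp_1(y)$ for all such $y$. Note that $|\con(w)-\con(w')|\le\|w-w'\|$.

We correct degrees by the following form of Hoffman's circulation theorem (see \cite{Sch}).

\begin{thm}\label{thm:flow}
Let $w_a$ and $c_a\ge0$ be real numbers indexed by a set of lifts in $T$, and let $k\in\mathbb Z^T$. Suppose that every 0-1 vector $y$ on $T$ satisfies
\[
\Big|s(ky)-\sum_aw_a\nabla_ay\Big|\le\sum_ac_a|\nabla_ay| .
\]
Then there are weights $x_a\in[w_a-c_a,w_a+c_a]$ with degree $k_u$ at each $u\in T$. They can be rounded to adjacent integers without changing these degrees.
\end{thm}

The main tool of this section is the next lemma.

\begin{lem}\label{lem:halve}
Let $\gamma=1/12$. There is an absolute constant $D_0$ such that the following hold in any frame, for any subgraph $H$ with $\|H\|\le D$.
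\begin{enumerate}
\item[(a)] If $D\ge D_0$, there is a random $\sigma\in\{\pm1\}^H$ that always satisfies $\|\sigma\|\le D^{1-\gamma}$, and such that $\Pr[\sigma|_S=\tau]\le(1/2+D^{-\gamma})^{|S|}$ for all $S,\tau$.
\item[(b)] If $p$ is a power of $1/2$ and $pD\ge D_0$, there is a $2p$-spread random $H'\subseteq H$ that contains each edge with probability $p$, and always satisfies $\|H'-pH\|=O((pD)^{1-\gamma})$.
\end{enumerate}
\end{lem}

We call $H'$ a \emph{$p$-sample} of $H$. Before proving the lemma, we derive a general form of Theorem \ref{thm:bip}.

\begin{pr}\label{pr:bip}
Let $T=A^+\cup B^-$. Let $H$ be a $D$-regular subgraph of crossing edges, with $\|H\|\le\Lambda D$ and $\con(H)\ge D/\Lambda$. Then $H$ has an $O_\Lambda(1/D)$-spread random proper $D$-edge-coloring.
\end{pr}

\begin{proof}
Implicit constants may depend on $\Lambda$. Let $J\subseteq H$ be $d$-regular, where $d$ is large, $\|J\|\le2\Lambda d$ and $\con(J)\ge d/(2\Lambda)$. We split $J$ into two regular graphs.

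Take a $p$-sample $J_0$ of $J$ with $p=\Theta(d^{-\gamma/2})$. Then $\|J_0\|$ and $\con(J_0)$ are both $\Theta(d^{1-\gamma/2})$. Sign $J\setminus J_0$ by Lemma \ref{lem:halve}(a), and let $J_+$ be the set of positive edges. With $\iota=d-2\lfloor d/2\rfloor$,
\[
\lfloor d/2\rfloor-\deg_{J_+}=\deg_{J_0/2}-\deg_{w'},\qquad\text{where } w'=\frac\sigma2+\frac{\iota J}{2d}.
\]
We have $\|w'\|=O(d^{1-\gamma})\le\con(J_0)/2$. So Theorem \ref{thm:flow}, with $w=c=1/2$ on $J_0$, extends $J_+$ by edges of $J_0$ to a $\lfloor d/2\rfloor$-regular graph $J_1$. Let $J_2=J\setminus J_1$. Then $\|J_i-J/2\|=O(d^{1-\gamma/2})$ for $i=1,2$. A set $S$ is divided between $J_1$ and $J_2$ in a prescribed way with probability at most
\[
\sum_{S_0\subseteq S}(2p)^{|S_0|}\big(\tfrac12+O(d^{-\gamma})\big)^{|S\setminus S_0|}=\big(\tfrac12+O(d^{-\gamma/2})\big)^{|S|}.
\]

Split $H$ recursively and independently in this way. Stop at the last depth $j$ at which $D/2^j$ exceeds a large constant, or take $j=0$ if there is none. A split changes $\|J\|/d$ and $\con(J)/d$ by $O(d^{-\gamma/2})$. Along a branch these errors form a geometric series with small sum, so the assumptions on $J$ persist. For the same reason, the assignment of edges to the $2^j$ leaves is $O(2^{-j})$-spread. Each leaf is a regular bipartite graph with half-edges. By K\"onig's theorem we can color it from its own palette, of size equal to its degree.
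\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bip}]
Every bipartite graph of maximum degree $\Delta$ is a subgraph of a $\Delta$-regular bipartite graph $G$. Let $A,B$ be the parts of $G$. Then all edges are crossing, and extending $y$ by zeros shows that $\con(\hat G)\ge q$. Apply Proposition \ref{pr:bip} to $\hat G$.
\end{proof}

It remains to prove Lemma \ref{lem:halve}. We use the following result, proved in Appendix \ref{app:A}.

\begin{lem}\label{lem:sign}
Let $\kappa>0$ be smaller than a suitable absolute constant, and let $N$ be a positive definite form. For $e$ in a finite set $E$, let $Q_e,\cA_e$ be nonzero positive semidefinite forms, and let $\cF_e$ be a form with $|\cF_e|\le\cA_e$. Suppose that
\[
\sum Q_e\le N,\qquad \tr_N(Q_e+\cA_e)\le\kappa^{11},\qquad \sum\tr_N(\cA_e)\cA_e\le\kappa^{11}N .
\]
Then there is a random pair $(x,\sigma)\in[-1,1]^E\times\{\pm1\}^E$ such that $|\sum x_eQ_e|$, $|\sum x_e\cF_e|$ and $\sum|\sigma_e-x_e|Q_e$ are always at most $2\kappa N$, and $\Pr[\sigma|_S=\tau]\le(1/2+4\kappa)^{|S|}$ for all $S,\tau$.
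\end{lem}

We verify the last hypothesis by a Caccioppoli-type inequality. A \emph{star} with center $o\in\tilde V$ is a form $\Gamma(z)=\sum_v\mu_v(z_v-z_o)^2$, where $v$ ranges over $\tilde V\cup\{*\}$ and $\mu\ge0$. Let $\rho(\Gamma)$ be the trace of $z\mapsto\Gamma(\bar z)$ relative to $\cE_K$. By \eqref{eq:basic}, $\rho(\Gamma)\le4|\mu|_1/K$.

\begin{lem}\label{lem:cacc}
If stars $\Gamma_i$ with centers $o_i$ satisfy $\sum\Gamma_i\le\Lambda\cE$, then $\sum\rho(\Gamma_i)z_{o_i}^2\le6\Lambda\cE_K(z)/K$ for all $z$.
\end{lem}

\begin{proof}
Let $h$ be a centered Gaussian vector with covariance $P\cE_K^{-1}P$. Then $\rho(\Gamma)=\E\Gamma(h)$ and $\E h_u^2\le1/K$. Since $P(I-P)\cE_K^{-1}P\le P^2$, we also have $\E[h_u(h-\bar h)_u]\le1/q$. The identity
\[
\cE(hz)=\sum_uz_u^2h_u(h-\bar h)_u+\frac12\sum_{u,v}P_{uv}h_uh_v(z_u-z_v)^2
\]
now gives $\E\,\cE(hz)\le2\cE_K(z)/K$. Finally, $(h_v-h_o)z_o=(h_vz_v-h_oz_o)-h_v(z_v-z_o)$, so
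\[
\rho(\Gamma_i)z_{o_i}^2\le2\E\Gamma_i(hz)+2\Gamma_i(z)/K .
\]
Sum over $i$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:halve}]
(a) Take $K=1$. For each lift $a$, choose an end $o(a)\ne*$ and regard $(\nabla_az)^2$ as a star with this center. By symmetry, the two lifts of an edge $e$ have the same value $\rho_e\in(0,4]$. Summing over the lifts of $e$ in $T$, define
\[
Q_e=\sum_a(\nabla_az)^2,\qquad \cF_e=\sum_a\nabla_a(\bar z^2),\qquad \cA_e=\sum_a\Big(\frac{3(\nabla_a\bar z)^2}{\sqrt{\rho_e}}+\sqrt{\rho_e}\,\bar z_{o(a)}^2\Big).
\]
For every $\alpha>0$,
\begin{equation}\label{eq:square}
|\bar z_v^2-\bar z_o^2|\le(1+1/\alpha)(\bar z_v-\bar z_o)^2+\alpha\bar z_o^2 .
\end{equation}
Thus $|\cF_e|\le\cA_e$. By \eqref{eq:basic}, $\tr_\cE Q_e\le48$ and $\tr_\cE\cA_e\le8\sqrt{\rho_e}\le16$. By Lemma \ref{lem:cacc}, $\sum_{e\in H}\tr_\cE(\cA_e)\cA_e\le(24+48)D\cE$. So Lemma \ref{lem:sign} applies with $N=D\cE$ and $\kappa=(72/D)^{1/11}$.

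We obtain $|Q_\sigma|\le4\kappa D\cE$. Evaluating $Q_x$ on coordinate vectors shows that $|\deg_x|\le2\kappa D$. For a 0-1 vector $z$, \eqref{eq:l1} therefore gives
\[
|\varphi_\sigma(z)|\le|\varphi_{\sigma-x}(z)|+|\varphi_x(z-\bar z^2)|+|\varphi_x(\bar z^2)|\le(2+8+2)\kappa D\cE(z).
\]
For large $D$ we have $12\kappa\le D^{-\gamma}$, which proves (a).

(b) Let $H_0=H$ and $d_i=D/2^i$. Apply (a) to $H_i$ with the bound $2d_i$, and let $H_{i+1}$ be one of the two sign classes, chosen by a fair coin. Then
\[
\|H_j-2^{-j}H\|\le\sum_{i<j}2^{i+1-j}(2d_i)^{1-\gamma}=O(d_j^{1-\gamma}).
\]
This also maintains the bound $\|H_j\|\le2d_j$ while $d_j\ge D_0$. The spread of $H_j$ is at most $\prod_{i<j}(1/2+d_i^{-\gamma})\le2^{1-j}$.
\end{proof}

\section{Proof of Theorem \ref{thm:gen}}\label{sec:gen}

Fix constants
\[
1/C\ll\beta\ll\theta\ll\eta\ll1/K\ll\eps\ll\zeta\ll1,
\]
each sufficiently small in terms of those to its right, with $K$ and $1/\eta$ powers of $2$. A random set is \emph{well spread} if it is $C'/q$-spread, where $C'$ depends only on the constants to the right of $1/C$. A probability is \emph{negligible} if it is at most $(nq)^{O(1)}\exp(-q/C')$ for such a $C'$. Since $q\ge C\log n$, negligible probabilities are as small as we wish. The notation $o(\cdot)$ refers to $q\to\infty$.

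We may assume that $G$ is $\Delta$-regular, at the cost of adding at most $\Delta+2$ vertices \cite[Proposition 2.1]{KK}. A \emph{near-clique} is a set $U\subseteq V$ of odd size at least $3$ with $|U|+e(U,V\setminus U)<(1+\eps)q$. For $3\le|U|\le\Delta$ the left side is at least $|U|(\Delta+2-|U|)\ge2\Delta$. Hence a near-clique satisfies
\begin{equation}\label{eq:near}
q\le|U|<(1+\eps)q,\qquad e(U,V\setminus U)<\eps q,
\end{equation}
and each of its vertices has at most $2\eps q$ non-neighbors in it. The theorem follows from two statements.

\begin{pr}\label{pr:main}
If $G$ is $\Delta$-regular, has no near-cliques, and $q\ge C\log n$, then $G$ has a well spread proper $q$-edge-coloring.
\end{pr}

\begin{lem}\label{lem:clique}
If $U$ is a near-clique, then every proper $q$-coloring of the edges leaving $U$ has a well spread proper extension to $G[U]$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
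If near-cliques $U,U'$ share a vertex, then they share at least $\Delta-2\eps q$ vertices. Every vertex of $U'$ then has more than $\eps q$ neighbors in $U$, and so lies in $U$. Thus distinct near-cliques are disjoint.

Form a $\Delta$-regular graph $G'$ on $V\times\{0,1\}$ as follows. An edge $uv$ inside a near-clique gives the two edges $(u,i)(v,1-i)$. Any other edge gives the two edges $(u,i)(v,i)$. Suppose that $U'$ is a near-clique of $G'$. If it meets $U\times\{0,1\}$ for a near-clique $U$ of $G$, then it contains an edge of this induced bipartite graph. The ends of that edge have fewer than $\eps q$ common neighbors, which is impossible in a near-clique. Otherwise $U'$, being connected, lies in one copy of $V$. It is then a near-clique of $G$, again a contradiction.

Apply Proposition \ref{pr:main} to $G'$ and restrict the coloring to $V\times\{0\}$. This colors the edges of $G$ that are not inside near-cliques. Extend it to each near-clique independently by Lemma \ref{lem:clique}.
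\end{proof}

Until the proof of Lemma \ref{lem:clique}, $G$ is as in Proposition \ref{pr:main}, and implicit constants depend only on $\eps$. We need three more lemmas. The first supplies the perfect matchings that we remove one at a time.

\begin{lem}\label{lem:pm}
For every $0<\beta'\le\eps/10$ there is a constant $L$ with the following property in the frame $\tilde V$. Let $H\subseteq\hat G$ be $D$-regular, with $D\ge L$ and $|Q_H/D-\cE|\le\eps\cE/4$. Then there is an $L/D$-spread random perfect matching of $H$ that always has norm at most $L$, and contains each edge with probability $(1\pm\beta')/D$.
\end{lem}

Taking $H=\hat G$ and $\beta'=\eps/10$, we fix a perfect matching $M$ with $\|M\|=O(1)$ in the frame $\tilde V$. The second lemma provides a well-connected bipartite subgraph.

\begin{lem}\label{lem:part}
There is a frame $T=A^+\cup B^-$ in which all edges of $M$ are crossing, every vertex lies in at least $q/3$ inner edges, and the following holds. Let $x$ give weight $2$ to ordinary crossing edges and weight $K$ to half-edges. Then every 0-1 vector $y$ on $T$ satisfies
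\[
\cp_K(y)=O(Q_x(y)/q),\qquad |\varphi_x(y)-(\Delta+K)s(y)|\le Q_x(y)/10 .
\]
\end{lem}

The third is proved in Appendix \ref{app:B}.

\begin{lem}\label{lem:mss}
Let $\omega_1,\dots,\omega_m$ be independent and finitely valued, and let $N$ be a positive definite form. Let $X_i$ be a positive semidefinite form determined by $\omega_1,\dots,\omega_i$. Suppose that $\cA_i=\E[X_i\mid\omega_1,\dots,\omega_{i-1}]$ is deterministic, and that $a_i=\tr_N\cA_i<1$. Then there is a distribution $\nu$, supported on outcomes with
\[
\sum X_i\le N+\sum\frac{\cA_i}{1-a_i},
\]
such that $\nu(\mathcal B)\le\Pr[\mathcal B]\prod_{i\in S}(1-a_i)^{-1}$ for every $S$ and every event $\mathcal B$ determined by $(\omega_i)_{i\in S}$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{pr:main}]
Except in Step 2 we use the frame of Lemma \ref{lem:part}, and identify $T$ with $V$. The construction runs as follows.
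\begin{itemize}
\item Set aside a regular bipartite graph $R$.
\item Remove random perfect matchings from the rest until a sparse graph $F$ remains.
\item Pair the inner edges of $F$ in $A$ with those in $B$, and give the pairs reserved colors.
\item Complete these color classes using $R$, and color what remains by Proposition \ref{pr:bip}.
\end{itemize}

\smallskip\noindent\textbf{Step 1: the reserve.}
Let $H$ be the union of a $2\eta$-sample of the ordinary crossing edges and a $K\eta$-sample of the half-edges. Let $H_0$ be a $\frac12$-sample of $H$, and fix any outcome. Then $\|H-\eta x\|$ and $\|H_0-\eta x/2\|$ are $o(q)$. Put $r=\lfloor3\eta(\Delta+K)/4\rfloor$, so that $\eta q/2\le r\le\eta q$. By Lemma \ref{lem:part}, every 0-1 vector $y$ satisfies
\[
|rs(y)-\varphi_{(H+H_0)/2}(y)|\le\eta Q_x(y)/10\le Q_{H\setminus H_0}(y)/2 .
\]
Theorem \ref{thm:flow}, with $w=c=1/2$ on $H\setminus H_0$, gives an $r$-regular graph $R$ with $H_0\subseteq R\subseteq H$. Hence
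\begin{equation}\label{eq:R}
\|R\|\le2K\eta q,\qquad \cp_K(y)=O(Q_R(y)/r)\quad\text{for all 0-1 vectors }y.
\end{equation}

\smallskip\noindent\textbf{Step 2: removing perfect matchings.}
We use the frame $\tilde V$, in which $\|R\|\le4K\eta q$ by the symmetry $v^+\leftrightarrow v^-$. Start with $H=\hat G\setminus R$, and let $D$ denote the current degree of $H$. Initially $|Q_H/D-\cE|\le\eps\cE/8$, and at least a third of the edges at each vertex are inner.

While $D>t:=\lfloor\theta q\rfloor$, choose a perfect matching $M'$ by Lemma \ref{lem:pm} with $\beta'=\beta$, give it a new color, and remove it from $H$. Abort if the inequality $|Q_H/D-\cE|\le\eps\cE/4$ fails, or if the proportion of inner edges at some vertex drops below $1/4$.

One step changes $Q_H/D$ by $(Q_H/D-Q_{M'})/(D-1)$. Relative to $\cE$, this form has operator norm $O(L/t)$, and its conditional expectation has norm $O(\beta/t)$. The total drift is therefore $O(\beta/\theta)<\eps/16$.

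The matrix Azuma inequality \cite{Tr} says that a sum of $m$ symmetric $k\times k$ martingale differences, each of norm at most $b$, has norm at least $\lambda$ with probability at most $2k\exp(-\lambda^2/(8mb^2))$. Applied to the stopped process, it shows that the first kind of failure has negligible probability. The proportion of inner edges at a vertex obeys the same bounds on increments and drift, so the second kind is negligible too.

Each matching is well spread given the earlier ones. We are left with a $t$-regular graph $F$ such that $\|F\|\le2t$ in the frame $\tilde V$, and each vertex $v$ lies in $d(v)\ge t/4$ inner edges of $F$.

\smallskip\noindent\textbf{Step 3: pairing the inner edges.}
Form a digraph on $V\cup\{*\}$ by directing each crossing edge of $F$ along its lift in $T$, and adding $t$ copies of each edge of $M$ directed against its lift. Indegree minus outdegree is $d(v)$ on $A$ and $-d(v)$ on $B$. So we can fix arc-disjoint directed paths such that $d(v)$ of them start at each $v\in B$, $d(v)$ of them end at each $v\in A$, and all other endpoints are $*$.

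Independently at each vertex, choose a uniformly random bijection between its inner edges and the paths having it as an endpoint. Each path now \emph{links} an edge in $A$ to an edge in $B$, or an inner edge to $*$. Every inner edge has two links. So the links form even cycles, and chains with both ends at $*$. Taking alternate links, we partition the inner edges into \emph{units}: linked pairs, and single edges linked to $*$.

Consider a unit with edges $uv$ in $A$ and $u'v'$ in $B$, linked by a path from $u'$ to $u$. For a single edge, replace the two absent vertices by $*$. The \emph{virtual pairs} of the unit are $(u^+,u'^-)$ and $(v^+,v'^-)$, where $*^\pm=*$. The ends of the first are joined by the lift of the path in $T$. The ends of the second are joined by the other lift of the path, together with one lift of each edge of the unit.

These walks use each lift of the multigraph $F+tM$ at most once. Thus, by \eqref{eq:l1}, every 0-1 vector $z$ satisfies
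\begin{equation}\label{eq:virtual}
\sum_{a\text{ virtual}}(\nabla_a\bar z)^2\le\sum_{\text{lifts }a\text{ of }F+tM}|\nabla_az|+2t|z-\bar z|_1=O(t)\cE(z).
\end{equation}

\smallskip\noindent\textbf{Step 4: coloring the units.}
For a unit $i$, define
\[
\Psi_i(z)=\sum_{a\text{ virtual in }i}(\nabla_a\bar z)^2+\frac1r\sum_{v\in V(i)}\ \sum_{a\in R,\ a\ni v}(\nabla_a\bar z)^2 .
\]
Its trace relative to $\cE_K$ is at most $24/K$. By \eqref{eq:R} and \eqref{eq:virtual}, $\sum_i\Psi_i(z)=O(Kt)\cE(z)$ for 0-1 vectors $z$.

Let $\ell=\lfloor\sqrt\theta q\rfloor$, and let $\omega_i\in[\ell]$ be a uniformly random \emph{class} for unit $i$. We apply Lemma \ref{lem:mss} on a direct sum of $\ell$ copies of $\mathbb R^{\tilde V}\times\mathbb R^V$, one for each class. On every copy take $N(z,\xi)=96\cE_K(z)/K+16|\xi|^2$. Let $X_i$ equal $\Psi_i(z)+\sum_{v\in V(i)}\xi_v^2$ on copy $\omega_i$, and zero on the others. Then $a_i\le1/2$.

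Choose the classes according to $\nu$. This assignment is $2/\ell$-spread. Each vertex lies in at most $16+2t/\ell<17$ units of each class, and every class satisfies
\begin{equation}\label{eq:thin}
\sum_{i\text{ in the class}}\Psi_i(z)\le100\cE_K(z)/K\qquad\text{for all 0-1 vectors }z.
\end{equation}
Abort if some class covers more than $r/K$ of the $R$-neighbors of some vertex. At most $rt$ units meet a given $R$-neighborhood. So for a given class and vertex, this has probability at most $\binom{rt}j(2/\ell)^j\le2^{-j}$, where $j=\lceil r/(4K)\rceil$. This is negligible.

Split each class greedily into $61$ families of vertex-disjoint units, some possibly empty. Give each family its own color, so that the color determines the class. This colors the inner edges with $k=61\ell$ new colors.

We check that this coloring is well spread. Let $S$ be a proper partial coloring of inner edges. Given the units, $S$ is contained in our coloring with probability at most $(2/\ell)^{|S|-j}$, where $j$ now counts the units consisting of two edges that have the same color in $S$.

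Let $J$ be a set of edges of $S$ in $A$. We bound the probability that each of them is linked to an edge of the same color in $S$. Choose for each the end at which this happens, and reveal the bijections on $A$. This specifies $|J|$ distinct paths. Since $S$ is proper, there is at most one suitable edge at the start of each path. A random bijection between $d$-sets takes $i$ prescribed values with probability at most $(\mathrm e/d)^i$. The probability in question is therefore at most $(8\mathrm e/t)^{|J|}$. Consequently
\[
\E\,(2/\ell)^{|S|-j}\le(2/\ell)^{|S|}\sum_J(4\mathrm e\ell/t)^{|J|}\le(2/\ell+8\mathrm e/t)^{|S|}.
\]

\smallskip\noindent\textbf{Step 5: completing the reserved colors.}
Consider the $k$ colors in turn. Let $W$ be the set of vertices covered by the current color, and let $R_W$ consist of the edges of $R$ that avoid $W$. Take a $p$-sample $H$ of the uncolored edges of $R_W$, where $d=pr$ is within a factor $2$ of a large constant depending only on $K$. Then $\|H\|=O(Kd)$. All these samples together have norm $O(kKd)\le r/(2K)$. Hence
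\begin{equation}\label{eq:sample}
\|H/d-R_W/r\|\le1/K .
\end{equation}
We show that $H$ always contains a perfect matching of $V\setminus W$. We add this matching to the current color class, and it is well spread because $H$ is.

Let $y$ be a 0-1 vector on $T\setminus W$. Let $y'$ be a 0-1 extension to $T$ that minimizes $Q_R$. Let $z$ be a 0-1 extension of $y'$ with $\cE_K(z)=\cp_K(y')=:Z$. Define another extension $y''$ of $y$ by rounding $\bar z$ to a nearest integer on $W$, and put $\psi=y''-\bar z$ on $T$.

If a lift of $R$ joins $v\in W$ to $u\in T\cup\{*\}$, then $|\psi_v|\le|z_u-\bar z_u|+|\bar z_u-\bar z_v|$. Square this, average over the $r$ lifts at $v$, and sum over $W$. Each vertex has at most $r/K$ $R$-neighbors in $W$, so \eqref{eq:basic} and \eqref{eq:thin} give $\sum_{v\in W}\psi_v^2=O(Z/K)$.

Off $W$ we have $\psi=z-\bar z$. Also $|\nabla_ay''|\le3((\nabla_a\bar z)^2+\psi_u^2+\psi_v^2)$ for $a=(u,v)$. The same bounds therefore give
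\begin{equation}\label{eq:W}
\sum_{a\text{ virtual}}|\nabla_ay''|+\frac1r\sum_{a\in R\setminus R_W}|\nabla_ay''|=O(Z/K),
\end{equation}
where the first sum is over the virtual pairs of the current color.

By \eqref{eq:R} and the choice of $y'$, we have $Z=O(Q_R(y'')/r)=O(Q_{R_W}(y)/r+Z/K)$. As $K$ is large, \eqref{eq:sample} now implies that $Z=O(Q_H(y)/d)$. Each vertex of $W$ lies in exactly one virtual pair, and $R$ is $r$-regular. So by \eqref{eq:W} and \eqref{eq:sample},
\[
\sum_{u\in T\setminus W}s(u)y_u=\frac{\varphi_R(y'')}r-\sum_{a\text{ virtual}}\nabla_ay''=\frac{\varphi_H(y)}d+O(Z/K).
\]
The error is at most $Q_H(y)/d$. Theorem \ref{thm:flow}, with $w=c=1/d$, gives the required matching.

\smallskip\noindent\textbf{Step 6: the remaining colors.}
The uncolored edges are all crossing. They form a regular graph whose degree $r+t-k\ge r/2$ is the number of unused colors. Its norm is at most $q$. It contains all of $R$ except for a subgraph of norm at most $r/(2K)$, so by \eqref{eq:R} its value of $\con$ is $\Omega(r)$. Proposition \ref{pr:bip} completes the coloring. Finally, condition on not aborting.
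\end{proof}

We now supply the proofs of Lemmas \ref{lem:pm}, \ref{lem:part} and \ref{lem:clique}.

\begin{proof}[Proof of Lemma \ref{lem:pm}]
Take a $p$-sample $H'$ of $H$, with $d=pD$ bounded but large enough that $\|H'/d-H/D\|\le\beta'/2$. Then $Q_{H'}/d\ge(1-\eps/4-\beta')\cE\ge\cE/2$. For 0-1 vectors $z$,
\[
|s(z)-\varphi_{H'}(z)/d|\le\beta'\cE(z)/2\le\beta'Q_{H'}(z)/d .
\]
Apply Theorem \ref{thm:flow}, and average over the two lifts of each edge. This gives weights $x_e=(1\pm\beta')/d$ on $H'$ with all degrees equal to $1$.

Let $U$ have odd size at least $3$, and let $z$ be the indicator of $U^+\cup U^-$. As $U$ is not a near-clique, $\cE(z)\ge2(1+\eps)$. So the weight of the edges leaving $U$, including half-edges, is at least $(1-\beta')Q_{H'}(z)/(2d)\ge1$. The ordinary edges inside $U$ thus have weight at most $(|U|-1)/2$.

By Edmonds' matching polytope theorem (see \cite{Sch}), these inequalities and the degree bounds imply that some random matching of $G$ has marginals $x$. Add the half-edges at its uncovered vertices. The result is a perfect matching of $H'$ with marginals $x$. It inherits its spread and its norm bound from $H'$.
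\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:part}]
Order the edges $i\in M$, and give them independent uniform signs $\omega_i$. Let $V_i\subseteq\tilde V$ consist of the copies of the vertices of $i$. Define $\sigma\in\{\pm1\}^{\tilde V}$ to be $\omega_i$ on the ends of one fixed lift of $i$, and $-\omega_i$ on the ends of the other. Then $T=\{\sigma=1\}$ is a frame in which $M$ is crossing. Put $b=P\sigma$, $\Theta=\operatorname{diag}(\sigma)$ and $\delta=K^{-1/5}$.

\smallskip\noindent\emph{Choosing the signs.}
For $z,\xi\in\mathbb R^{\tilde V}$, write $g=\bar z^2$ and consider the forms
\begin{align*}
S_1&=\sum_u\sigma_u\bar\xi_u\bar z_u=\xi^{\mathsf T}P\Theta Pz,\\
S_2&=\sum_{(u,v)}P_{uv}(\sigma_u+\sigma_v+\sigma_u\sigma_v)(\bar z_u-\bar z_v)^2,\\
S_3&=\sum_us(u)(1+\sigma_u)b_ug_u=\sum_{(u,v)}P_{uv}\sigma_u\sigma_v(g_u-g_v)-\sum_{\text{lifts }a\text{ of }M}\sigma_a\nabla_a\bar g .
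\end{align*}
Here $(u,v)$ ranges over the lifts of ordinary edges, and $\sigma_a$ is the sign on the ends of $a$. Set aside the terms with a factor $\sigma_u\sigma_v$ for which $(u,v)$ is a lift of $M$. They contribute $O(\cE(z)/q)$ to $S_2$. By \eqref{eq:l1}, the same holds for $S_3$ when $z$ is a 0-1 vector.

Assign every other term to the last sign $\omega_i$ on which it depends. This writes the rest of $S_j$ as $\sum_iY_i^j$, where $Y_i^j$ has mean zero given the earlier signs.

For $o\in\tilde V$, let $o'$ be the other end of the lift of $M$ at $o$. Define the star
\[
\Gamma_o(z)=\sum_vP_{ov}(z_v-z_o)^2+(z_{o'}-z_o)^2 .
\]
Then $\sum_o\Gamma_o=O(\cE)$. Put $\rho_i=1/q+\sum_{o\in V_i}\rho(\Gamma_o)$ and $\alpha_i=\sqrt{K\rho_i}=O(1)$, and let
\[
\cA_i=\sum_{o\in V_i}\Big(\frac{\Gamma_o(\bar z)+\bar\xi_o^2}{\alpha_i}+\alpha_i\bar z_o^2\Big),\qquad N=\cE_K(z)+|\xi|^2 .
\]
By \eqref{eq:square} and the identity $\bar g_o=(1-1/q)g_o+\sum_vP_{ov}(g_v-g_o)$, there is a constant $c$ with $|Y_i^j|\le c\cA_i$ for all $i,j$. Moreover, $\tr_N\cA_i=O(\alpha_i/K)$.

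By symmetry, $\rho_i\le1/q+2\rho(\Gamma_o)+2\rho(\Gamma_{o'})$ for each $o\in V_i$, where $\rho(\Gamma_*)=0$. Also $z_o^2\le2z_{o'}^2+2\Gamma_o(z)$. So Lemma \ref{lem:cacc} gives $\sum_i\rho_i\sum_{o\in V_i}z_o^2=O(\cE_K(z)/K)$. It follows that $\sum_i\tr_N(\cA_i)\cA_i=O(N/K)$.

Apply Lemma \ref{lem:mss} with $X_i$ the direct sum of the six forms $c\cA_i\pm Y_i^j$, and with $K^{-1/2}N$ on each summand. Then $a_i=O(K^{-1/2})$, and $|\sum_iY_i^j|=O(K^{-1/2})N$ on the support of $\nu$. Each $b_u$ depends on at most $q$ signs. By Hoeffding's inequality,
\[
\nu(|b_u|>\delta)\le2\exp\big(O(K^{-1/2}q)-\delta^2q/4\big),
\]
which is negligible. We can therefore fix the signs so that
\begin{equation}\label{eq:signs}
|b_u|\le\delta,\qquad |P\Theta\bar z|^2\le\delta\cE_K(z),\qquad |S_2|\le\delta\cE_K(z),\qquad |S_3|\le\delta\cE_K(z)
\end{equation}
for all $u$ and $z$, where the last bound is asserted only for 0-1 vectors. Each $u\in\tilde V$ has $(\Delta+qb_u)/2$ neighbors in $T$. This proves the claim about inner edges.

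\smallskip\noindent\emph{Extending a cut.}
We first show that every 0-1 vector $f$ satisfies
\begin{equation}\label{eq:bf}
|bf|^2=O(\delta)\cE_K(f).
\end{equation}
The vector $bf-P\Theta\bar f$ has entries $\sum_vP_{uv}\sigma_v(f_u-\bar f_v)$, so its $\ell_1$ norm is at most $4\cE(f)$. Taking the inner product with $bf$ gives $|bf|^2\le|bf||P\Theta\bar f|+4\delta\cE(f)$, and \eqref{eq:bf} follows.

Now let $y$ be a 0-1 vector on $T$, and put $\Xi=Q_x(y)/q$. Extend $y$ to a real vector $z$ by letting $z_u$, for $u\notin T$, be the average of $y$ over the neighbors of $u$ in $T$. Put $Z=\cE_K(z)$. By convexity $|z|^2=O(|y|^2)$, so $K|z|^2/q=O(\Xi)$.

Let $f$ be obtained by rounding $z$ to nearest integers. For $u\notin T$ we have $|z_u-f_u|\le|z_u-z_v|$ for each neighbor $v\in T$. Hence $|z-f|^2=O(Z)$ and $\cE_K(f)=O(Z)$. By \eqref{eq:bf}, $|bz|^2=O(\delta Z)$.

Set $w=z-\bar z$ and $j_u=\sum_vP_{uv}(1+\sigma_v)(z_u-z_v)$. The vector $j$ vanishes off $T$, and $|j|^2=O(\Xi)$. Expanding its definition gives
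\[
(I-P\Theta)w=j+z/q-bz+P\Theta\bar z .
\]
By \eqref{eq:signs}, $(P\Theta)^2$ has operator norm at most $\sqrt{3\delta}$. So $I-P\Theta$ has a bounded inverse, and $|w|^2=O(\Xi+\delta Z)$. Next,
\[
\cE(\bar z)=4\sum_{(u,v)\text{ in }T}P_{uv}(\bar z_u-\bar z_v)^2-S_2+\frac{|\bar z|^2}q=O(\Xi+|w|^2+\delta Z).
\]
Thus $Z\le2\cE(\bar z)+4|w|^2+K|z|^2/q=O(\Xi+\delta Z)$, and so $Z=O(\Xi)$. As $f$ extends $y$, we get $\cp_K(y)\le\cE_K(f)=O(\Xi)$.

Finally, $\deg_x(u)=\Delta+K+qb_u$ for $u\in T$. By \eqref{eq:l1} and \eqref{eq:signs},
\[
\Big|\sum_{u\in T}s(u)b_uy_u\Big|\le\delta|f-\bar f^2|_1+|S_3(f)|/2=O(\delta\,\Xi).
\]
This gives the second inequality of the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:clique}]
Let $m=|U|$. In this proof implicit constants are absolute, and probabilities are negligible with $m$ in place of $n$.

We use the following fact. Suppose that a bipartite graph has parts of size $h\ge10$, and that each vertex misses at most $h/10$ vertices of the other part. Then a uniformly random perfect matching is $5/h$-spread. Indeed, given fewer than $h/2$ of its edges, any further edge can be switched out along a $4$-cycle in at least $h/5$ ways, and distinct switchings give distinct matchings. This handles sets of size at most $h/2$.

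For larger sets, note that $e(X,Y)\ge0.8h(|X|+|Y|-h)$ for all subsets $X,Y$ of the two parts. By the max-flow min-cut theorem, the graph supports a doubly stochastic matrix with entries at most $1.25/h$. Its permanent is at least $h!/h^h$ by the Egorychev--Falikman theorem (see \cite{vLW}), so there are at least $0.8^hh!$ perfect matchings. A set of $j>h/2$ edges thus has probability at most $1.25^h(h-j)!/h!\le(5/h)^j$.

\smallskip\noindent\emph{Parity.}
Call a color \emph{excluded} at $v\in U$ if it appears on an edge leaving $U$ at $v$. We exclude one further color at every vertex. Let $\mathcal O$ be the set of colors that appear on an even number of leaving edges. As $e(U,V\setminus U)\equiv q-1\pmod2$, the size of $\mathcal O$ is odd. By \eqref{eq:near}, more than $(1-\eps)q$ colors appear on no leaving edge.

Assign the colors of $\mathcal O$ to distinct vertices, so that each vertex with a leaving edge gets a color that appears on no leaving edge. Assign one arbitrary color to the remaining $m-|\mathcal O|<2\eps q$ vertices, whose number is even. Let $V_c$ be the set of vertices of $U$ at which $c$ is not excluded. Then $|V_c|$ is even, $|U\setminus V_c|\le4\eps q$, and there are at most $2q$ exclusions in all. Each $v$ lies in exactly $\deg_{G[U]}(v)$ of the sets $V_c$.

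Split $U=A\cup B$ with $|A|=|B|+1$. Put $k_1=|A|+1$, $k_2=\lceil\sqrt\zeta q\rceil$ and $D=q-k_1-k_2$. At least $q/2-3\eps q$ colors appear on no leaving edge and are excluded at a single vertex, which lies in $A$. These vertices are distinct. Call $D$ such colors \emph{final}. For each other color $c$ we find a perfect matching of $V_c$, so that these matchings are disjoint and cover all inner edges.

\smallskip\noindent\emph{Most inner edges.}
The inner edges form a subgraph of two copies of $K_{|A|}$ joined by a perfect matching. That graph is $|A|$-regular, and by \eqref{eq:near} it has no near-cliques. So Proposition \ref{pr:main} gives a well spread coloring of the inner edges with $k_1$ non-final colors. Each vertex misses at most $3\eps q$ of these. Call one of these colors \emph{good} if it misses at most $\sqrt\eps q$ vertices. All but $4\sqrt\eps q$ of them are good.

Uncolor the edges whose color is not good, or is excluded at one of their ends. At a given vertex, at most $2q$ edge--color pairs are excluded at the other end. By spread, the probability that $\eps q$ of them occur is negligible. Here and below we abort on negligible events. Now each vertex misses $O(\sqrt\eps q)$ of the $k_1$ colors, and each good color misses $O(\sqrt\eps q)$ vertices.

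Consider the good colors $c$ in turn. Uncolor uniformly random sets of $c$-edges in $A$ and in $B$. Choose their sizes so that $c$ misses the same number $h\in\{2\lfloor\zeta q\rfloor,2\lfloor\zeta q\rfloor+1\}$ of vertices of $V_c$ on each side. This is possible since $|V_c|$ is even. Match these vertices by a uniformly random perfect matching of uncolored crossing edges.

Each edge is uncolored here with probability at most $5\zeta$, independently for different colors. By Chernoff's inequality, except with negligible probability each vertex is at all times in at most $5\zeta q$ uncolored inner edges and at most $5\zeta q$ colored crossing edges. Thus, when $c$ is considered, each vertex has at most $6\zeta q$ unavailable partners on the other side. By the hypergeometric tail bound, except with negligible probability $c$ misses at most $\zeta q/10$ of them. So the fact above applies, and the matchings exist and are well spread.

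\smallskip\noindent\emph{The remaining inner edges.}
Let $\mathcal C$ be the set of colors that are neither good nor final, so that $k_2\le|\mathcal C|\le2\sqrt\zeta q$. The numbers $e_A,e_B$ of uncolored edges inside $A,B$ lie between $\zeta q^2/3$ and $2\zeta q^2$. Put $i_c=(|V_c\cap A|-|V_c\cap B|)/2$, an integer that vanishes for final colors. Counting degrees gives $e_A-e_B=\sum_{c\in\mathcal C}i_c$. Also $|i_c|\le3\eps q$ and $\sum_{c\in\mathcal C}|i_c|\le2q$.

For each $c\in\mathcal C$, give color $c$ to $|i_c|$ disjoint uncolored edges in $V_c$, inside $A$ if $i_c>0$ and inside $B$ otherwise. Choose them one at a time, uniformly. There are always at least $\zeta q^2/4$ choices, so this stage is well spread.

Equally many uncolored edges now remain inside $A$ and $B$. Pair them by a uniformly random bijection. Give each pair in turn a uniformly random color of $\mathcal C$ that is neither excluded nor used at its vertices, and that has been given to fewer than $\zeta^{1/4}q$ pairs. At least $k_2/2$ colors are always available. Let $S$ be a proper partial coloring, and let $J$ be a set of its edges in $A$. The probability that each edge of $J$ is paired with an edge of the same color in $S$ is at most $(4\mathrm em/(\zeta q^2))^{|J|}$. The calculation at the end of Step 4 now shows that this stage is well spread.

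Each $c\in\mathcal C$ misses equally many vertices of $V_c$ on the two sides, and at least $q/3$ on each. Complete these colors in turn by uniformly random perfect matchings of uncolored crossing edges. Throughout, each vertex has at most $3\sqrt\zeta q$ unavailable partners, so the fact applies again.

\smallskip\noindent\emph{The final colors.}
Let $H$ consist of the uncolored edges, together with half-edges at the $D$ vertices where final colors are excluded. It is a $D$-regular crossing subgraph of $\hat K_m$. We apply Proposition \ref{pr:bip} with $K_m$ in place of $G$.

Clearly $\|H\|\le m$. Let $y$ be a 0-1 vector that takes its less frequent value $j$ times. Then $Q_H(y)\ge mj/5$, and $Q_H(y)=D\ge q/3$ if $y\equiv1$. Extending $y$ by its more frequent value gives $\cp_1(y)\le j+2$. Hence $\con(H)=\Omega(q)$, and $H$ has a well spread coloring with the final colors. These appear on no leaving edge, so the resulting coloring is proper.
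\end{proof}

\section{Proof of Theorem \ref{thm:lists}}\label{sec:lists}

We use the following result of Frankston, Kahn, Narayanan and Park \cite{FKNP}.

\begin{thm}\label{thm:fknp}
There is an absolute constant $C_0$ with the following property. Suppose that a family of subsets of a finite set $X$, each of size at most $\ell$, supports a $p$-spread distribution. Keep each element of $X$ independently with probability $\min\{1,C_0p\log\ell\}$. Then the resulting set contains a member of the family with probability tending to $1$ as $\ell\to\infty$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:lists}]
If $q\le\lceil C\log n\rceil$, then every list is $[q]$ and Vizing's theorem applies. Otherwise, for $C$ large enough, Theorem \ref{thm:gen} applies. Use Theorem \ref{thm:fknp} with $X=E(G)\times[q]$ and $\ell=n^2$. It shows that, with high probability, $G$ is colorable from lists containing each color independently with probability $C\log n/(2q)$. By Chernoff's inequality and a union bound, with high probability all these lists have size at most $C\log n$. Adding uniformly random colors couples them with the lists in the theorem.
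\end{proof}

\appendix
\section{Spread Signings of Quadratic Forms}\label{app:A}

In this appendix we prove Lemma \ref{lem:sign}. The potential is of the type used by Ezeunala and Jiang \cite{EJ} and by Kathuria \cite{Ka} in their algorithms for the Kadison--Singer problem, and goes back to a variational formula of Lehner. We add a term that enforces spread, suggested by Bansal's sub-isotropic rounding \cite{Ba}. Notation is local to each appendix.

\begin{proof}[Proof of Lemma \ref{lem:sign}]
Assume $N=I$. We work with symmetric matrices that have two diagonal blocks, each of twice the original dimension. Put
\begin{gather*}
B_e=(Q_e\oplus-Q_e)\oplus(\cF_e\oplus-\cF_e),\qquad A_e^1=(Q_e\oplus Q_e)\oplus0,\qquad A_e^2=0\oplus(\cA_e\oplus\cA_e),\\
C_e^1=A_e^1+A_e^2,\qquad C_e^2=A_e^2,\qquad \eta_e(X)=\sum_{l=1}^2\tr(C_e^lX)A_e^l .
\end{gather*}
The hypotheses give $\sum\eta_e(I)\le2\kappa^{11}I$. Let $c=\kappa^{-3}$ and $\alpha=1-\kappa$. Fix a probability vector $\lambda$ on the pairs $(S,\tau)$, and set
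\[
\Psi(x)=\sum_{S,\tau}\lambda_{S,\tau}\prod_{e\in S}(1+\tau_ex_e)^\alpha .
\]

\noindent\emph{The minimization.}
We maintain disjoint sets of \emph{alive} and \emph{heavy} coordinates. Initially $x=0$ and all coordinates are alive. Write $\psi_e=1-x_e^2$ and $\eta=c\sum_{e\text{ alive}}\psi_e\eta_e$. We minimize $t+\rho\tr X+\kappa^3\Psi(x)$ subject to
\begin{equation}\label{eq:constraint}
X^{-1}+\sum_ex_eB_e+\kappa\sum_{e\text{ heavy}}A_e^1+\eta(X)\le tI .
\end{equation}
The variables are $t$, the positive definite matrix $X$, and the alive coordinates $x_e\in[-\alpha,\alpha]$.

The point $x=0$, $X=\kappa^{-4}I$, $t=3\kappa^4$ is feasible. Choose $\rho>0$ so that its value is $4\kappa^4+\kappa^3$. Taking traces in \eqref{eq:constraint} shows that $t>0$. So a bound on the objective bounds $t$, $X$ and $X^{-1}$, and the minimum is attained.

At a minimizer, if an alive coordinate has $|x_e|=\alpha$, remove it from the alive set. Otherwise, if an alive coordinate has $\tr(C_e^1X)\ge1/c$, declare it heavy instead of alive. Since $\psi_e\ge\kappa$, both operations preserve \eqref{eq:constraint}. Then minimize again. We claim that one of the operations is possible as long as some coordinate is alive.

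\smallskip\noindent\emph{A direction of descent.}
Suppose not, and let $m\ge1$ be the number of alive coordinates. Sums over $e$ now range over these. For fixed $x$ the problem is convex and strictly feasible. So there is a Lagrange multiplier $W\ge0$ with
\begin{equation}\label{eq:kkt}
X^{-1}WX^{-1}=\rho I+\eta^*(W).
\end{equation}
Thus $W$ is positive definite, and equality holds in \eqref{eq:constraint}.

The positive linear map $Z\mapsto X\eta^*(Z)X$ sends $W$ to $W-\rho X^2$, so its powers tend to zero. Hence $\mathcal L(Z)=X^{-1}ZX^{-1}-\eta(Z)$ is invertible. By the implicit function theorem, equality in \eqref{eq:constraint}, with $t$ fixed, locally defines $X$ as a smooth function of $x$.

Let dots denote derivatives along a line with direction $h\in\mathbb R^m$. Put $p_e^l=\tr(WA_e^l)>0$ and $g_e^l=\tr(C_e^lX)\in(0,1/c)$. Differentiating once,
\[
Y:=X^{-1}\dot XX^{-1}=\sum_eh_eB_e+\sum_{e,l}w_e^lA_e^l,\qquad w_e^l=-2cx_eh_eg_e^l+c\psi_e\dot g_e^l .
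\]
We use the Euclidean norms
\[
\|h\|^2=\sum_{e,l}p_e^lg_e^lh_e^2,\qquad \|w\|^2=\sum_{e,l}p_e^lg_e^l(w_e^l)^2,\qquad \|Y\|^2=\tr(WYXY).
\]
By Cauchy--Schwarz, $(\dot g_e^l)^2\le g_e^l\tr(C_e^lXYXYX)$. With \eqref{eq:kkt}, this gives
\begin{equation}\label{eq:cs}
c\sum_{e,l}\psi_ep_e^l(\dot g_e^l)^2/g_e^l\le\tr\big(\eta^*(W)XYXYX\big)\le\|Y\|^2 .
\end{equation}
As $cg_e^l<1$, it follows that $\|w\|^2\le8\|h\|^2+2\|Y\|^2/c$.

If $-A\le B\le A$, then $B=A^{1/2}ZA^{1/2}$ for a contraction $Z$, and so $\tr(WBXB)\le\tr(WA)\tr(AX)$. Applied to each block, this shows that the linear map $(h,w)\mapsto Y$ on $\mathbb R^{3m}$ has squared Hilbert--Schmidt norm at most $3m$. So fewer than $\kappa m$ of its squared singular values exceed $3/\kappa$.

Since $w$ is linear in $h$, there is a subspace of directions $h$, of codimension less than $\kappa m$, on which $\|Y\|^2\le3(\|h\|^2+\|w\|^2)/\kappa$. On this subspace $\|Y\|^2\le30\|h\|^2/\kappa$.

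Differentiating twice,
\[
\mathcal L(\ddot X)=2YXY-2c\sum_eh_e^2\eta_e(X)-4c\sum_ex_eh_e\eta_e(\dot X).
\]
Take the inner product with $W$, and use \eqref{eq:kkt}, \eqref{eq:cs} and $\psi_e\ge\kappa$. For nonzero $h$ in our subspace,
\begin{align*}
\rho\tr\ddot X&\le2\|Y\|^2-2c\|h\|^2+4\sqrt{c/\kappa}\,\|h\|\|Y\|\\
&\le(60\kappa^{-1}-2\kappa^{-3}+22\kappa^{-5/2})\|h\|^2<0 .
\end{align*}

The Hessian of $\Psi$ has the form $\alpha^2H-\alpha\operatorname{diag}(H)$ with $H\ge0$. Rescale the coordinates so that the nonzero diagonal entries of $H$ equal $1$. Then fewer than $\alpha m$ eigenvalues of $H$ exceed $1/\alpha$. So $\ddot\Psi\le0$ on a subspace of codimension less than $\alpha m$. The two subspaces share a nonzero vector, which contradicts minimality and proves the claim.

\smallskip\noindent\emph{Rounding.}
When no coordinate is alive, the objective is still at most $4\kappa^4+\kappa^3$. So $t\le2\kappa^3$ and $\Psi(x)\le1+4\kappa$. By \eqref{eq:constraint}, $x$ lies in the compact subset of $[-\alpha,\alpha]^E$ defined by
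\[
\Big|\sum x_eQ_e\Big|\le2\kappa^3N,\qquad \Big|\sum x_e\cF_e\Big|\le2\kappa^3N,\qquad \sum_{|x_e|<\alpha}Q_e\le2\kappa^2N .
\]
Since $\lambda$ was arbitrary, the minimax theorem gives a random $x$ in this set with $\E\prod_{e\in S}(1+\tau_ex_e)^\alpha\le1+4\kappa$ for all $S,\tau$.

If $|x_e|=\alpha$, let $\sigma_e$ be the sign of $x_e$. Choose the other $\sigma_e$ independently with mean $x_e$. Then $\sum|\sigma_e-x_e|Q_e\le(\kappa+4\kappa^2)N$. Also $\Pr[\sigma_e=\tau_e\mid x]\le(1+\kappa)2^{-\alpha}(1+\tau_ex_e)^\alpha$. For $S\ne\emptyset$ we conclude that
\[
\Pr[\sigma|_S=\tau]\le(1+4\kappa)\big((1+\kappa)2^{-\alpha}\big)^{|S|}\le(1/2+4\kappa)^{|S|}.\qedhere
\]
\end{proof}

\section{A Spread Form of the Marcus--Spielman--Srivastava Theorem}\label{app:B}

In this appendix we prove Lemma \ref{lem:mss}. The existence of one good outcome comes from the barrier method of \cite{MSS}, extended to matrices of higher rank by Cohen and by Br\"and\'en \cite{Br}. The additional point is the bound on $\nu$. It is analogous to the bound of Haeupler, Saha and Srinivasan \cite{HSS} for the local lemma, which was used for edge-colorings in \cite{JP}.

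For a list $\mathbf Y$ of positive semidefinite matrices, let $p_{\mathbf Y}(Z)=\prod_{Y\in\mathbf Y}(1-\partial_Y)\det Z$, where $Z$ is symmetric and $\partial_Y$ is the directional derivative. Say that $Z$ is \emph{above} $p=p_{\mathbf Y}$ if $p(Z+Y)>0$ for all $Y\ge0$. Put $\Phi_Y^p=\partial_Yp/p$.

We use two facts from \cite[Sections 3 and 5]{MSS}. Let $Z$ be above $p$, and let $Y,Y'\ge0$. First, $p(Z+t_1Y+t_2Y')$ is real stable, and in particular $p(Z+tY)$ has only real roots. Second, $\Phi_{Y'}^p(Z+tY)$ is nonnegative, nonincreasing and convex for $t\ge0$.

\begin{lem}\label{lem:barrier}
Let $Z$ be above $p$, let $Y,Y'\ge0$, and suppose that $\Phi_Y^p(Z)\le a<1$. Put $p^+=(1-\partial_Y)p$. Then:
\begin{enumerate}
\item[(a)] $Z$ is above $p^+$, and $\Phi_{Y'}^{p^+}(Z)\ge\Phi_{Y'}^p(Z)$.
\item[(b)] $\Phi_{Y'}^{p^+}(Z+Y/(1-a))\le\Phi_{Y'}^p(Z)$.
\item[(c)] $Z-Y$ is above $p$.
\end{enumerate}
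\end{lem}

\begin{proof}
We have $p^+=p(1-\Phi_Y^p)$ and
\[
\Phi_{Y'}^{p^+}=\Phi_{Y'}^p-\frac{\partial_Y\Phi_{Y'}^p}{1-\Phi_Y^p}.
\]
Monotonicity gives (a), and convexity gives (b). For (c), let $Z'\ge Z$. The roots of $t\mapsto p(Z'-tY)$ are positive, and their reciprocals sum to $\Phi_Y^p(Z')<1$. So they all exceed $1$, and $p(Z'-Y)>0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mss}]
Let $B=N+\sum\cA_i/(1-a_i)$. Call a list \emph{admissible} if $B$ is above the polynomial of each of its sublists. Unless stated otherwise, functions are evaluated at $B$.

We have $\Phi_{\cA_j}^{\det}(N)=a_j$. Starting at $N$, apply (a) and (b) along any sublist of $(\cA_1,\dots,\cA_m)$, and then use monotonicity. This shows that $(\cA_1,\dots,\cA_m)$ is admissible, and that $\Phi_{\cA_j}^p\le a_j$ for the polynomial $p$ of every sublist.

We define $\nu$ sequentially, keeping $\mathbf Y_i=(X_1,\dots,X_i,\cA_{i+1},\dots,\cA_m)$ admissible. At step $i$, let $p$ be the polynomial of $\mathbf Y_{i-1}$ with $\cA_i$ omitted. Let $\phi=\Phi_{X_i}^p$, regarded as a function of $\omega_i$. Write $\E$ for expectation under the original law of $\omega_i$. By linearity and admissibility, $\E\phi=\Phi_{\cA_i}^p<1$.

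Choose $\omega_i$ with density proportional to $(1-\phi)_+$ with respect to its original law. Then $\phi<1$. By (a), passing to a sublist can only decrease $\Phi_{X_i}$, so $\mathbf Y_i$ is admissible. At the end, repeated use of (c) shows that $B-\sum X_i$ is above $\det$, and hence is positive definite.

Now fix $S$ and values $(\tau_i)_{i\in S}$. Let $R_i=p_{\mathbf Y_i'}/p_{\mathbf Y_i}$, where $\mathbf Y_i'$ omits from $\mathbf Y_i$ the $\cA_j$ with $j\in S$ and $j>i$. Then $R_0\le\prod_{j\in S}(1-a_j)^{-1}$ and $R_m=1$.

At step $i$, define $p'$ and $\phi'$ like $p$ and $\phi$, but with these $\cA_j$ omitted as well. By (a), $0\le\phi'\le\phi$. Also $R_i=p'(1-\phi')/(p(1-\phi))$. If $i\notin S$, the conditional $\nu$-expectation of $R_i$ is
\[
\frac{p'}p\left(1+\frac{\E[(\phi-\phi')1_{\phi<1}]}{\E(1-\phi)_+}\right)\le\frac{p'}p\left(1+\frac{\E(\phi-\phi')}{\E(1-\phi)}\right)=R_{i-1}.
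\]
If $i\in S$, the conditional $\nu$-expectation of $R_i1_{\omega_i=\tau_i}$ is at most
\[
\Pr[\omega_i=\tau_i]\frac{p'}{p\,\E(1-\phi)}=\Pr[\omega_i=\tau_i]R_{i-1}.
\]
Therefore $\nu(\omega|_S=\tau)\le R_0\Pr[\omega|_S=\tau]$. Summing over the values $\tau$ in $\mathcal B$ completes the proof.
\end{proof}

\end{document}
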